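\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\sse}{\subseteq}
\newcommand{\re}{\restriction}
\newcommand{\ra}{\rightarrow}
\newcommand{\lgl}{\langle}
\newcommand{\rgl}{\rangle}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Erdos}{Erd\H{o}s}
\newcommand{\Komjath}{Komj\'{a}th}
\newcommand{\Nesetril}{Ne\v{s}et\v{r}il}
\newcommand{\Rodl}{R\"{o}dl}

\title[Clique-free Ramsey theory with infinitely many colors]{The Ramsey theory of clique-free hypergraphs\\ with infinitely many colors}
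\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $2\le r\le n$, let $\ka$ be any cardinal, and let $\bB$ be a finite $n$-partite $r$-uniform hypergraph. We construct in ZFC an $r$-uniform hypergraph with no clique on $n+1$ vertices, every $\ka$-coloring of whose edges has a monochromatic induced copy of $\bB$. The result also covers classes of targets $\bB$ of unbounded chromatic number. Thus the theorems of Folkman and of \Nesetril\ and \Rodl\ on cliques hold in every uniformity for any number of colors. The hypergraphs are coded by towers of trees, in which the passing numbers of each tree are nodes of the preceding one.
\end{abstract}

\maketitle

\section{Overview}\label{sec.overview}

Dobrinen's papers \cite{DobrinenJML20,DobrinenII} treat finite colorings of the countable universal triangle-free graph. Their main tool is a tree in which edges are recorded by passing numbers. Here we use trees of this kind in another range of the partition problem for clique-free structures: the number of colors is infinite, the target is finite, and the host may be uncountable. The published results in this range which preserve the clique number are consistency theorems. Our proofs use neither forcing nor large cardinals.

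In Section~\ref{sec.towers} we define towers of coding trees and prove a Ramsey theorem for them. In Section~\ref{sec.copies} we apply that theorem twice, once to control colors and once to exclude cliques.

\section{Introduction}\label{sec.intro}

An \emph{$r$-graph} is an $r$-uniform hypergraph, and $K^r_n$ is the complete $r$-graph on $n$ vertices. For $r$-graphs $\bY$ and $\bB$ and a cardinal $\ka$, we write
$$
\bY\ra(\bB)_\ka
$$
if for every coloring of the edges of $\bY$ with $\ka$ colors, there is an induced copy of $\bB$ in $\bY$ all of whose edges have the same color.

In 1967, \Erdos\ and Hajnal \cite{EH67} asked whether a graph satisfying $\bY\ra(K^2_n)_\ka$ can avoid $K^2_{n+1}$. For finite $\ka$, the positive answer is due to Folkman \cite{Folkman70} for two colors and to \Nesetril\ and \Rodl\ \cite{NR76} in general. The latter authors extended it to all finite hypergraphs in \cite{NR77}. One form of their theorem says that the Henson graph $\mathcal{H}_{n+1}$, the countable universal homogeneous $K^2_{n+1}$-free graph, satisfies $\mathcal{H}_{n+1}\ra(\bB)_\ka$ for each finite $K^2_{n+1}$-free graph $\bB$ and each finite $\ka$.

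There are two ways to make this statement infinite. One may ask for an infinite target, which leads to big Ramsey degrees. Or one may allow infinitely many colors, as \Erdos\ and Hajnal did. Then the host must be large, since a graph with at most $2^{\ka}$ vertices is a union of $\ka$ bipartite graphs. Shelah \cite{Shelah89} proved by forcing that a $K^2_4$-free graph $\bY$ with $\bY\ra(K^2_3)_\om$ consistently exists, and \Komjath\ and Shelah \cite{KS93} obtained a consistency theorem preserving clique numbers for all graphs. In ZFC, Hajnal \cite{Hajnal91} proved that for each finite graph $\bB$ and each $\ka$ there is a graph $\bY$ with $\bY\ra(\bB)_\ka$, with no restriction on the cliques of $\bY$. The reader may consult Reiher's survey \cite{Reiher24} for this history.

Our main theorem is stated in terms of a parameter which we call \emph{width} (Definition~\ref{defn.width}). An $r$-graph is \emph{$n$-partite} if its vertices can be split into $n$ classes so that no edge meets a class twice. Every $n$-partite $r$-graph has width at most $n$, and there are graphs of width $3$ with arbitrarily large chromatic number.
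\vskip.1in

\noindent{\bf Theorem \ref{thm.main}.}
Let $2\le r\le n$, let $\ka$ be an infinite cardinal, and let $\bB$ be a finite $r$-graph of width at most $n$. Then there is a $K^r_{n+1}$-free $r$-graph $\bW$ with fewer than $\beth_\om(\ka)$ vertices such that $\bW\ra(\bB)_\ka$.
\vskip.1in

The bound on cliques is best possible whenever $\bB$ contains $K^r_n$. In particular the clique number is preserved for all complete $r$-graphs and for all finite perfect graphs. The smallest instance, $\bB=K^2_3$, gives a $K^2_4$-free graph which is not a union of countably many triangle-free graphs.

For $r\ge 3$, a condition on each vertex separately is enough.
\vskip.1in

\noindent{\bf Theorem \ref{thm.links}.}
Let $3\le r\le n$, and let $\bB$ be a finite ordered $r$-graph in which the forward link of each vertex has width at most $n-1$. Then for each infinite $\ka$ there is a $K^r_{n+1}$-free $r$-graph $\bZ$ such that $\bZ\ra(\bB)_\ka$. This applies with $n=r$ to every finite linear $r$-graph.
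\vskip.1in

We do not obtain the whole \Nesetril--\Rodl\ theorem for infinitely many colors. For example, we do not show that every finite triangle-free graph has a triangle-free host. Nor do we answer Shelah's question \cite[Question 8.12]{Shelah666} on countably infinite targets. Some restriction on targets is necessary, as Hajnal and \Komjath\ \cite{HK88} showed that consistently some graph of size $\aleph_1$ has no host at all, even for two colors.

The proof rests on one feature of coding trees. The edges from a node to the nodes above it are not determined by that node. They are determined by the passing numbers of its extensions. So when an edge is colored, the later edges at its last vertex are not yet known, and we may choose them afterwards. Iterating this produces an $n$-ary relation which cannot be seen by any coloring of $(n-1)$-tuples, and we use that relation to exclude $K^r_{n+1}$.

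Several ingredients are borrowed. Coding by passing numbers comes from the work of Sauer \cite{Sauer06} and Dobrinen \cite{DobrinenJML20}. Lemma~\ref{lem.step} adapts the ramification argument of \Erdos\ and Rado \cite{ER56}. Comparing the levels of overlapping tuples, as in Definition~\ref{defn.fan}, is modeled on the stepping-up method of \Erdos, Hajnal and Rado \cite{EHR65}. The case $r=2$ of Theorem~\ref{thm.induced}(a) is an ordered form of Hajnal's theorem, and the product argument in Theorem~\ref{thm.main} is standard.

The other infinite version of the problem has advanced a great deal since \cite{DobrinenII}. Exact big Ramsey degrees are now known for all finitely constrained binary free amalgamation classes \cite{BCDHKVZ}, while Hu \cite{Hu26} has shown that the degrees can be infinite for finitely constrained classes with ternary relations. Those results concern finitely many colors and countable hosts, and are not used here.

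\section{Review}\label{sec.review}

This section fixes notation and states the one partition theorem which we quote.

\subsection{Ordered hypergraphs}\label{subsec.hyper}

From now on, the vertex set of each $r$-graph is well-ordered, and edges are written as increasing $r$-tuples. We allow $r=1$. An \emph{embedding} is an increasing map which takes edges to edges and non-edges to non-edges. The copy of $\bB$ in the relation $\bY\ra(\bB)_\ka$ is required to be the image of an embedding. This only strengthens the statements in Section~\ref{sec.intro}. A \emph{homomorphism} is a map $g$, not necessarily one-to-one, such that for each edge $v_1<\dots<v_r$, the tuple $(g(v_1),\dots,g(v_r))$ is increasing and is an edge.

Let $r\ge 2$ and let $v$ be a vertex of a finite $r$-graph $\bB$. The \emph{forward link} $\bL_v$ is the $(r-1)$-graph on the vertices above $v$ whose edges are those $e$ for which $\{v\}\cup e$ is an edge of $\bB$. We let $\bL(\bB)$ denote the disjoint union of all the forward links, placed one after another.

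\begin{defn}[Width]\label{defn.width}
A \emph{layering} of a finite $r$-graph $\bB$, where $r\ge2$, is a map $h$ from its vertices into $\om$ which is strictly increasing along each edge. Let
$$
D_h(v)=\{h(u): u \text{ belongs to an edge of }\bL_v\}.
$$
We say that $\bB$ has \emph{width at most $n$} if it has a layering $h$ such that $|D_h(v)|\le n-2$ whenever $h(v)>0$. An unordered $r$-graph has width at most $n$ if this holds for some ordering of its vertices.
\end{defn}

If $\bB$ is $n$-partite, number its classes $0,\dots,n-1$ and order the vertices class by class. The class number is then a layering which witnesses width at most $n$. For another example, take a finite shift graph, whose vertices are pairs $(a,b)$ of integers with $0\le a<b\le N$, with $(a,b)$ joined to $(b,c)$. Add one vertex $v$ joined to all others. The layering $h(v)=0$, $h(a,b)=a+1$ shows that the width is at most $3$. The chromatic number of these graphs tends to infinity with $N$.

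\subsection{Cardinals and sequences}\label{subsec.card}

Throughout, $\ka$ is an infinite cardinal. Let $\beth_0(\ka)=\ka$ and $\beth_{j+1}(\ka)=2^{\beth_j(\ka)}$, and let $\beth_\om(\ka)$ be the supremum of these. A set is \emph{small} if its cardinality is less than $\beth_\om(\ka)$. Smallness is preserved by finite products, power sets and cardinal successors. It does not change if $\ka$ is replaced by a larger small cardinal.

For a set $Q$ and an ordinal $\lambda$, we let $Q^{<\lambda}$ denote the tree of sequences from $Q$ of length less than $\lambda$. The length of $s$ is $|s|$, and $s\sqsubset t$ means that $s$ is a proper initial segment of $t$. If $s\sqsubset t$, then $t(|s|)\in Q$ is the \emph{passing number} of $t$ at $s$. We identify members of $[S]^k$ with increasing $k$-tuples when $S$ is ordered.

\begin{thm}[\Erdos--Rado \cite{ER56}]\label{thm.ER}
Let $\mu$ be an infinite cardinal and $k\ge 1$. For each coloring of $[\beth_{k-1}(\mu)^+]^k$ with $\mu$ colors, there is a homogeneous set of order type $\mu^+$.
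\end{thm}

\section{Towers of coding trees}\label{sec.towers}

Subsections \ref{subsec.towers} and \ref{subsec.RT} contain the Ramsey theory of towers. In Subsection \ref{subsec.labels} we use a tower to code an $r$-graph whose edge colorings reduce to a simple form.

\subsection{Chains and traces}\label{subsec.towers}

\begin{defn}[Tower]\label{defn.tower}
Let $P$ be a nonempty well-ordered set and $\chi$ an infinite cardinal. We define well-ordered sets $T_k=T_k(P,\chi)$ for $k\ge1$. Let $T_1=P$. Given $T_k$, let
$$
\mu_k=|T_k|+\chi,\qquad \lambda_k=(2^{\mu_k})^+,\qquad T_{k+1}=T_k^{<\lambda_k},
$$
and fix a well-ordering of $T_{k+1}$ in which shorter sequences come first.

Next we define the \emph{chains} of $T_k$, which are certain $k$-tuples from $T_k$, and their \emph{traces}, which are members of $P$. Each $p\in T_1$ is a chain of $T_1$ with trace $p$. A tuple $(t_1,\dots,t_{k+1})$ is a chain of $T_{k+1}$ if $t_1\sqsubset\dots\sqsubset t_{k+1}$ and the tuple of passing numbers
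$$
\big(t_{k+1}(|t_1|),\dots,t_{k+1}(|t_k|)\big)
$$
is a chain of $T_k$. Its trace is the trace of this chain of $T_k$.
\end{defn}

Chains are increasing in the well-ordering of $T_k$. If $P$ and $\chi$ are small, then so is each $T_k$. A single node may begin chains with many different traces, but the next lemma shows that this cannot happen inside a set all of whose $k$-tuples are chains.

\begin{lem}\label{lem.coherent}
Let $N\ge k$, and let $t_1,\dots,t_N\in T_k$ be such that $(t_{j_1},\dots,t_{j_k})$ is a chain whenever $j_1<\dots<j_k$. Then the trace of $(t_{j_1},\dots,t_{j_k})$ depends only on $j_1$.
\end{lem}

\begin{proof}
This is trivial for $k=1$. Assume it for $k$, and let $t_1,\dots,t_N\in T_{k+1}$ satisfy the hypothesis for $k+1$. Any two of these nodes lie in a common chain, so $t_1\sqsubset\dots\sqsubset t_N$. For $j<N$ let $u_j=t_N(|t_j|)$. Then $t_l(|t_j|)=u_j$ for all $l>j$. If $j_1<\dots<j_k<N$, then $(t_{j_1},\dots,t_{j_k},t_N)$ is a chain, and hence so is $(u_{j_1},\dots,u_{j_k})$. Thus the induction hypothesis applies to $u_1,\dots,u_{N-1}$. Finally, the trace of $(t_{j_1},\dots,t_{j_{k+1}})$ equals that of $(u_{j_1},\dots,u_{j_k})$.
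\end{proof}

\subsection{The Ramsey theorem for towers}\label{subsec.RT}

The following lemma produces an end-homogeneous sequence with prescribed passing numbers. We first find the place of a node in the \Erdos--Rado ramification, and only then choose the passing number at that node.

\begin{lem}\label{lem.step}
Let $Q$ be a nonempty well-ordered set, let $\mu\ge|Q|$ be infinite, and let $\lambda=(2^\mu)^+$. Let $k\ge1$, and let $c$ color the $\sqsubset$-increasing $(k+1)$-tuples from $Q^{<\lambda}$ with colors from $\mu$. Then there are nodes $x_q\in Q^{<\lambda}$, for $q\in Q$, and a function $g:[Q]^k\ra\mu$ such that
\begin{enumerate}
\item $x_q\sqsubset x_{q'}$ and $x_{q'}(|x_q|)=q$ whenever $q<q'$;
\item $c(x_{q_1},\dots,x_{q_k},x_{q'})=g(q_1,\dots,q_k)$ whenever $q_1<\dots<q_k<q'$.
\end{enumerate}
\end{lem}

\begin{proof}
A \emph{record} is a pair $\rho=(q,g)$ with $q\in Q$ and $g:[Q_{<q}]^k\ra\mu$. For $q'<q$, let $\rho\re q'$ be the record $(q',g\re[Q_{<q'}]^k)$. There are at most $2^\mu$ records.

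We build a sequence $b$ from $Q$ in stages. At each completed stage $\xi$, we define $b(\xi)$ and assign to one new record $\rho$ the ordinal $\eta(\rho)=\xi$. The following will hold for each assigned record $\rho=(q,g)$.
\begin{enumerate}
\item[(a)] $b(\eta(\rho))=q$.
\item[(b)] For each $q'<q$, the record $\rho\re q'$ is assigned, and $\eta(\rho\re q')<\eta(\rho)$.
\item[(c)] For all $q_1<\dots<q_k<q$,
$$
g(q_1,\dots,q_k)=c\big(b\re\eta(\rho\re q_1),\dots,b\re\eta(\rho\re q_k),\,b\re\eta(\rho)\big).
$$
\end{enumerate}

Suppose all stages before $\xi<\lambda$ are completed, and let $x=b\re\xi$. We attempt to define records $\rho_q$ and nodes $x_q\sqsubset x$ by recursion on $q\in Q$. Given $x_{q'}$ for all $q'<q$, let $\rho_q=(q,g_q)$, where
$$
g_q(q_1,\dots,q_k)=c(x_{q_1},\dots,x_{q_k},x).
$$
If $\rho_q$ is already assigned, let $x_q=b\re\eta(\rho_q)$ and continue. Since $\rho_q\re q'=\rho_{q'}$ for $q'<q$, condition (b) shows that the nodes $x_q$ are $\sqsubset$-increasing. So $c$ is defined on the tuples used above. If $\rho_q$ is not yet assigned, stop the recursion, set $\eta(\rho_q)=\xi$ and $b(\xi)=q$, and declare stage $\xi$ completed. Conditions (a)--(c) then hold for $\rho_q$.

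Different completed stages use different records. Since there are fewer than $\lambda$ records, there is a first stage $\xi<\lambda$ at which the recursion does not stop. At this stage $x_q$ is defined for all $q\in Q$. Let $g=\bigcup_q g_q$, extended arbitrarily to $[Q]^k$ if $Q$ has a last element. Conditions (a) and (b) give (1), and (c) applied to $\rho_{q'}$ gives (2).
\end{proof}

\begin{thm}[Ramsey Theorem for Towers]\label{thm.tower}
Let $c$ color the chains of $T_k(P,\chi)$ with $\chi$ colors. Then there is an increasing map $p\mapsto t_p$ from $P$ into $T_k(P,\chi)$ such that for all $p_1<\dots<p_k$ in $P$,
\begin{enumerate}
\item $(t_{p_1},\dots,t_{p_k})$ is a chain with trace $p_1$;
\item the color of this chain depends only on $p_1$.
\end{enumerate}
\end{thm}

\begin{proof}
For $k=1$, take the identity map. Assume the theorem for $k$, and let $c$ color the chains of $T_{k+1}$ with colors from $\chi$. Extend $c$ arbitrarily to all $\sqsubset$-increasing $(k+1)$-tuples. Apply Lemma~\ref{lem.step} with $Q=T_k$ and $\mu=\mu_k$ to obtain nodes $x_q$ and a function $g$, which we may take to have values in $\chi$. Chains of $T_k$ are increasing, so $g$ colors them. The induction hypothesis for $g$ gives an increasing map $p\mapsto q_p$ from $P$ into $T_k$. Let $t_p=x_{q_p}$.

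Suppose $p_1<\dots<p_{k+1}$. The nodes $t_{p_1},\dots,t_{p_{k+1}}$ are $\sqsubset$-increasing. The passing numbers of the last one at the others are $q_{p_1},\dots,q_{p_k}$, and these form a chain with trace $p_1$. This proves (1). The color of $(t_{p_1},\dots,t_{p_{k+1}})$ is $g(q_{p_1},\dots,q_{p_k})$, which depends only on $p_1$.
\end{proof}

\subsection{The hypergraph coded by a set of labels}\label{subsec.labels}

Fix $r\ge2$ and an infinite well-ordered set $S$, whose members we call \emph{indices}. A \emph{label} is a pair $p=(m_p,E_p)$, where $m_p\in S$ and $E_p\sse[S_{>m_p}]^{r-1}$. We think of $E_p$ as a possible forward link for a vertex with index $m_p$. Let $\Lambda$ be a nonempty set of labels, well-ordered so that $m_p<m_q$ implies $p<q$.

\begin{defn}\label{defn.Y}
Let $T=T_r(\Lambda,\ka^{|S|})$. The $r$-graph $\bY(\Lambda)$ has vertex set $T\times S$, ordered lexicographically. A tuple
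$$
\big((t_1,m_1),\dots,(t_r,m_r)\big)
$$
is an edge if and only if $m_1<\dots<m_r$ and $(t_1,\dots,t_r)$ is a chain whose trace $p$ satisfies $m_p=m_1$ and $\{m_2,\dots,m_r\}\in E_p$.
\end{defn}

If $S$ is small, then so is $\bY(\Lambda)$. The next lemma describes the cliques of $\bY(\Lambda)$, and the theorem after it describes its colorings.

\begin{lem}\label{lem.clique}
Let $N\ge r$, and suppose $(t_1,m_1)<\dots<(t_N,m_N)$ is a clique in $\bY(\Lambda)$. Then $m_1<\dots<m_N$, and for each $j\le N-r+1$ there is a label $p\in\Lambda$ with $m_p=m_j$ and
$$
[\{m_{j+1},\dots,m_N\}]^{r-1}\sse E_p.
$$
\end{lem}

\begin{proof}
Any two of the vertices lie in a common edge, so the indices increase. Every increasing $r$-tuple from $t_1,\dots,t_N$ is a chain. By Lemma~\ref{lem.coherent}, those beginning with $t_j$ have a common trace $p$. This label is as required, by the definition of the edges.
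\end{proof}

\begin{thm}[Reduction to Labels]\label{thm.reduction}
Let $c$ color the edges of $\bY(\Lambda)$ with $\ka$ colors. Then there are an increasing map $p\mapsto y_p$ from $\Lambda$ into $\bY(\Lambda)$ and functions $f_p:E_p\ra\ka$, for $p\in\Lambda$, with the following property. For all $p_1<\dots<p_r$ in $\Lambda$, the tuple $(y_{p_1},\dots,y_{p_r})$ is an edge if and only if the set $e=\{m_{p_2},\dots,m_{p_r}\}$ belongs to $E_{p_1}$, and in that case its color is $f_{p_1}(e)$.
\end{thm}

\begin{proof}
To each chain $(t_1,\dots,t_r)$ of $T$, with trace $p$, assign the function on $E_p$ given by
$$
(m_2,\dots,m_r)\longmapsto c\big((t_1,m_p),(t_2,m_2),\dots,(t_r,m_r)\big).
$$
This colors the chains by partial functions from $[S]^{r-1}$ to $\ka$, of which there are at most $\ka^{|S|}$. Let $p\mapsto t_p$ be given by Theorem~\ref{thm.tower}. Let $f_p$ be the common color of the chains $(t_p,t_{p_2},\dots,t_{p_r})$ with $p<p_2<\dots<p_r$. If there are no such chains, let $f_p:E_p\ra\ka$ be arbitrary. Set $y_p=(t_p,m_p)$.

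Suppose $p_1<\dots<p_r$. Then $(t_{p_1},\dots,t_{p_r})$ is a chain with trace $p_1$, and $m_{p_1}\le\dots\le m_{p_r}$. If $e\in E_{p_1}$, then $e$ has $r-1$ elements, all above $m_{p_1}$, so these inequalities are strict. Both assertions now follow from Definition~\ref{defn.Y}.
\end{proof}

\begin{rem}
The color $f_{p_1}(e)$ depends on the whole label of the first vertex of the edge, but only on the indices of the other vertices. Hence, once indices have been chosen for the vertices of a finite target, the label of each vertex may be chosen without regard to the other labels. Both constructions in the next section use this freedom.
\end{rem}

\section{Monochromatic copies}\label{sec.copies}

We first find induced copies of arbitrary finite $r$-graphs. Next we find monochromatic homomorphic images inside a $K^r_{n+1}$-free host. A product of the two hosts then proves the main theorem.

\subsection{Induced copies}\label{subsec.induced}

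\begin{thm}[Induced Copies]\label{thm.induced}
Let $\bB$ be a finite $r$-graph, where $r\ge1$, and let $\ka$ be infinite.
\begin{enumerate}
\item[(a)] There is a small $r$-graph $\bZ$ such that $\bZ\ra(\bB)_\ka$.
\item[(b)] Suppose $3\le r\le n$, and there is a small $K^{r-1}_n$-free $(r-1)$-graph $\bZ_0$ with $\bZ_0\ra(\bL(\bB))_\ka$. Then $\bZ$ can be taken to be $K^r_{n+1}$-free.
\end{enumerate}
\end{thm}

\begin{proof}
We prove (a) by induction on $r$, and obtain (b) from the induction step. For $r=1$, let $\bZ$ have vertex set $\ka^+$, with the even ordinals as its edges. In any $\ka$-coloring, one color class is unbounded in $\ka^+$. So is the set of odd ordinals, and hence we can embed $\bB$ one vertex at a time.

Let $r\ge2$, and let $\bB$ have vertices $1<\dots<N$. Fix a small $(r-1)$-graph $\bZ_0$ with $\bZ_0\ra(\bL(\bB))_\ka$, given by the induction hypothesis in (a) and by assumption in (b). Let $\mu=2^\ka+|\bZ_0|$ and $S=\beth_{N-1}(\mu)^+$. For (a), let $\Lambda$ be the set of all labels. For (b), let $\Lambda$ be the set of labels $p$ for which $E_p$ is $K^{r-1}_n$-free. Let $\bZ=\bY(\Lambda)$. In case (b), Lemma~\ref{lem.clique} with $j=1$ shows that $\bZ$ is $K^r_{n+1}$-free.

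Given a $\ka$-coloring of the edges of $\bZ$, let $y_p$ and $f_p$ be as in Theorem~\ref{thm.reduction}. For $1\le j\le N$ and indices $m<m_1<\dots<m_{N-1}$, let $I_j(m,m_1,\dots,m_{N-1})$ be the set of colors $i$ for which there is a label $p\in\Lambda$ with $m_p=m$ such that
\begin{enumerate}
\item[(i)] the map $j+l\mapsto m_l$, for $1\le l\le N-j$, is an embedding of $\bL_j$ into $(S,E_p)$;
\item[(ii)] $f_p$ has value $i$ on each edge of the image.
\end{enumerate}
The sequence $\lgl I_1,\dots,I_N\rgl$ is a coloring of $[S]^N$ with at most $2^\ka$ colors. By Theorem~\ref{thm.ER}, there is a set $H\sse S$ of order type $\mu^+$ on which each $I_j$ has a constant value $J_j$.

We claim that the sets $J_j$ have a common element. Let $m=\min H$. Choose an increasing map from $\bZ_0$ into $H\setminus\{m\}$, and let $E$ be the image of the edge set. Then $p=(m,E)$ belongs to $\Lambda$, and $f_p$ is a $\ka$-coloring of a copy of $\bZ_0$. Hence there is an embedded copy of $\bL(\bB)$ in $(H\setminus\{m\},E)$ on whose edges $f_p$ has a constant value $i$. This copy contains a copy of each $\bL_j$. Since $H$ has no last element, we may add larger members of $H$ to the vertices of that copy to reach $N-1$ indices. The label $p$ then witnesses that $i\in J_j$.

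Now take any $m_1<\dots<m_N$ in $H$. For each $j$, since $i\in J_j$, there is a label $p_j$ with index $m_j$ such that $l\mapsto m_l$, for $l>j$, embeds $\bL_j$ into $(S,E_{p_j})$ with all edges of color $i$ under $f_{p_j}$. We have $p_1<\dots<p_N$. By Theorem~\ref{thm.reduction}, for $j_1<\dots<j_r$, the tuple $(y_{p_{j_1}},\dots,y_{p_{j_r}})$ is an edge exactly when $\{j_2,\dots,j_r\}$ is an edge of $\bL_{j_1}$, and its color is then $i$. Thus $j\mapsto y_{p_j}$ is an embedding of $\bB$ with monochromatic image.
\end{proof}

\subsection{Fans}\label{subsec.fans}

Fix $2\le r\le n$ and let $k=n-1$. We now take the set of indices to be a tower itself. Let
$$
\theta=\beth_r(\ka)^+,\qquad P=(2^\ka)^+\times\theta,\qquad S=T_k(P,2^\ka),
$$
where $P$ is ordered lexicographically. The \emph{level} of a chain of $S$ is the first coordinate of its trace.

\begin{defn}[Fan]\label{defn.fan}
A \emph{fan} is a pair $(m,\ep)$, where $m\in S$ and $\ep$ is an infinite subset of $S_{>m}$, for which there are ordinals $a<b$ with the following property. Each increasing $k$-tuple from $\{m\}\cup\ep$ is a chain, and its level is $a$ if it begins with $m$, and $b$ otherwise.
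\end{defn}

Let $\Lambda_n$ be the set of labels $(m,[\ep]^{r-1})$, where $(m,\ep)$ is a fan. Fans exist, by Theorem~\ref{thm.tower}. Since a fan can be recovered from its label, we identify the two. Let $\bY_n=\bY(\Lambda_n)$. This is a small $r$-graph.

\begin{lem}\label{lem.free}
$\bY_n$ is $K^r_{n+1}$-free.
\end{lem}

\begin{proof}
Suppose there is a clique on $n+1$ vertices, with indices $m_1<\dots<m_{n+1}$. As $n\ge r$, Lemma~\ref{lem.clique} applies with $j=1$ and with $j=2$. It gives fans $(m_1,\ep_1)$ and $(m_2,\ep_2)$ such that
$$
m_2,\dots,m_{n+1}\in\ep_1\qquad\text{and}\qquad m_3,\dots,m_{n+1}\in\ep_2.
$$
Here we use that both lists have at least $r-1$ terms. Consider the $k$-tuples $(m_2,\dots,m_n)$ and $(m_3,\dots,m_{n+1})$. Both lie in $\ep_1$, so they are chains of the same level. In the second fan, the first tuple begins with $m_2$ and the second lies in $\ep_2$, so their levels differ. This is a contradiction.
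\end{proof}

\begin{thm}[Homomorphic Copies]\label{thm.hom}
For each coloring of the edges of $\bY_n$ with $\ka$ colors, there is a color $i$ such that every finite $r$-graph of width at most $n$ has a homomorphism into $\bY_n$ taking all its edges to edges of color $i$.
\end{thm}

\begin{proof}
Let $y_p$ and $f_p$, for $p\in\Lambda_n$, be given by Theorem~\ref{thm.reduction}. Consider a chain of $S$, with first term $m$ and with $s$ as its set of $n-2$ remaining terms. Let $I(m,s)$ be the set of colors $i$ for which there is a fan $p=(m,\ep)$ such that $s\sse\ep$ and $f_p$ has value $i$ on every member of $[s]^{r-1}$. Then $I$ colors the chains of $S$ with at most $2^\ka$ colors.

Apply Theorem~\ref{thm.tower} to $I$. We obtain an increasing map $q\mapsto s_q$ from $P$ into $S$ and sets $J_q\sse\ka$ such that each increasing $k$-tuple from its range beginning with $s_q$ is a chain with trace $q$ and color $J_q$. The cardinal $\theta$ is regular and greater than $2^\ka$. So for each $a<(2^\ka)^+$ there is a set $A_a\sse\{a\}\times\theta$ of size $\theta$ on which $J_q$ is constant. There are $a<b$ for which these constant values agree; call the common value $J$. Choose $q^*\in A_a$, and let
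$$
m^*=s_{q^*},\qquad \ep^*=\{s_q:q\in A_b\}.
$$
Then $p^*=(m^*,\ep^*)$ is a fan, and $I$ has value $J$ on \emph{every} increasing $k$-tuple from $\{m^*\}\cup\ep^*$, whether or not it begins with $m^*$.

By Theorem~\ref{thm.ER}, there are $u_1<u_2<\cdots$ in $\ep^*$ and a color $i$ such that $f_{p^*}$ has value $i$ on all $(r-1)$-subsets of $\{u_l:1\le l<\om\}$. The fan $p^*$ witnesses that $i\in I(m^*,\{u_1,\dots,u_{n-2}\})=J$. It follows that:
\begin{enumerate}
\item[$(*)$] For each $l\ge1$ and each set $s\sse\{u_{l'}:l'>l\}$ of size $n-2$, there is a fan $p=(u_l,\ep)$ with $s\sse\ep$ such that $f_p$ has value $i$ on $[s]^{r-1}$.
\end{enumerate}

Let $\bB$ have width at most $n$, witnessed by the layering $h$. We choose a fan $p_v$ for each vertex $v$. If $h(v)=0$, let $p_v=p^*$. If $h(v)>0$, then $D_h(v)$ consists of at most $n-2$ integers greater than $h(v)$. Enlarge $\{u_l:l\in D_h(v)\}$ to a set $s\sse\{u_l:l>h(v)\}$ of size $n-2$, and let $p_v$ be given by $(*)$ for $h(v)$ and $s$. Writing $u_0=m^*$, the index of $p_v$ is $u_{h(v)}$ in both cases.

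Let $v_1<\dots<v_r$ be an edge of $\bB$. Since $h$ increases along it, we have $p_{v_1}<\dots<p_{v_r}$. By the choice of $p_{v_1}$, the set $\{u_{h(v_2)},\dots,u_{h(v_r)}\}$ belongs to $E_{p_{v_1}}$, and $f_{p_{v_1}}$ gives it color $i$. By Theorem~\ref{thm.reduction}, $(y_{p_{v_1}},\dots,y_{p_{v_r}})$ is an edge of color $i$. Hence $v\mapsto y_{p_v}$ is the required homomorphism.
\end{proof}

\begin{rem}
The fans given by $(*)$ need not lie inside $\ep^*$. Indeed, by the proof of Lemma~\ref{lem.free}, each of them contains at most $n-2$ members of $\ep^*$. This is why the argument produces $K^r_n$ in a host without $K^r_{n+1}$.
\end{rem}

\subsection{The main theorem}\label{subsec.main}

\begin{thm}\label{thm.main}
Let $2\le r\le n$, let $\ka$ be an infinite cardinal, and let $\bB$ be a finite $r$-graph of width at most $n$. Then there is a $K^r_{n+1}$-free $r$-graph $\bW$ with fewer than $\beth_\om(\ka)$ vertices such that $\bW\ra(\bB)_\ka$.
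\end{thm}

\begin{proof}
Let $\ka'=\ka^{|\bY_n|}$, which is small. By Theorem~\ref{thm.induced}(a), there is a small $r$-graph $\bZ$ with $\bZ\ra(\bB)_{\ka'}$. Let $\bW$ have vertex set $\bZ\times\bY_n$, ordered lexicographically. Its edges are the tuples
$$
\big((z_1,y_1),\dots,(z_r,y_r)\big)
$$
such that $z_1<\dots<z_r$ is an edge of $\bZ$ and $y_1<\dots<y_r$ is an edge of $\bY_n$. A clique of $\bW$ on $n+1$ vertices would project to one of $\bY_n$, so $\bW$ is $K^r_{n+1}$-free by Lemma~\ref{lem.free}.

Let $c$ be a $\ka$-coloring of the edges of $\bW$. Color each edge $(z_1,\dots,z_r)$ of $\bZ$ by the function
$$
(y_1,\dots,y_r)\longmapsto c\big((z_1,y_1),\dots,(z_r,y_r)\big),
$$
defined on the edges of $\bY_n$. There are at most $\ka'$ such functions. So there is an embedding $e$ of $\bB$ into $\bZ$ such that all edges of its image have the same color $\varphi$. Now $\varphi$ is a $\ka$-coloring of the edges of $\bY_n$. By Theorem~\ref{thm.hom}, there is a homomorphism $g$ of $\bB$ into $\bY_n$ taking all edges to edges of a single $\varphi$-color $i$.

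The map $v\mapsto(e(v),g(v))$ is increasing. It takes non-edges to non-edges, because $e$ does. It takes each edge to an edge of $\bW$ whose $c$-color is $i$. Its image is therefore a monochromatic induced copy of $\bB$.
\end{proof}

\begin{thm}\label{thm.links}
Let $3\le r\le n$, and let $\bB$ be a finite ordered $r$-graph in which the forward link of each vertex has width at most $n-1$. Then for each infinite $\ka$ there is a $K^r_{n+1}$-free $r$-graph $\bZ$ such that $\bZ\ra(\bB)_\ka$. This applies with $n=r$ to every finite linear $r$-graph.
\end{thm}

\begin{proof}
The union of layerings of the links witnesses that $\bL(\bB)$ has width at most $n-1$. Theorem~\ref{thm.main}, applied with $r-1$ and $n-1$, gives the host $\bZ_0$ required in Theorem~\ref{thm.induced}(b).

If $\bB$ is linear, meaning that two edges share at most one vertex, then in any ordering the edges of each forward link are pairwise disjoint. Assign to each vertex of such an edge its position $0,\dots,r-2$ in that edge, and assign $0$ to the other vertices. In this layering no vertex of positive layer begins an edge, so the width is at most $r-1$.
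\end{proof}

\begin{cor}\label{cor.cliques}
Let $\ka$ be any cardinal.
\begin{enumerate}
\item For all $2\le r\le n$, there is a $K^r_{n+1}$-free $r$-graph $\bW$ with $\bW\ra(K^r_n)_\ka$.
\item If $\bB$ is a finite graph whose chromatic number equals its clique number, then there is a graph $\bW$ with the same clique number such that $\bW\ra(\bB)_\ka$.
\item For each $n\ge3$, there is a $K^2_{n+1}$-free graph which is not a union of $\ka$ many $K^2_n$-free graphs.
\end{enumerate}
\end{cor}

\begin{proof}
We may enlarge $\ka$ to be infinite. Parts (1) and (2) follow from Theorem~\ref{thm.main}, since $n$-partite $r$-graphs have width at most $n$; part (2) is trivial if $\bB$ has no edges. For (3), take $\bW$ from (1) with $r=2$. If $\bW$ is the union of graphs $G_i$, for $i<\ka$, color each edge by the least $i$ such that it belongs to $G_i$. A monochromatic copy of $K^2_n$ lies inside a single $G_i$.
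\end{proof}

\end{document}
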